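\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\na}{\mathrm{na}}

\begin{document}

\title[Coupled cscK metrics]{On the coupled constant scalar curvature K\"ahler metrics\\---existence, uniqueness and stability}
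\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions to the coupled cscK equations of Datar and Pingali are controlled to all orders by their entropy. The proof rests on the estimates of Chen and Cheng for scalar curvature equations with a singular twisting form. As an application, we prove that coupled cscK metrics exist if and only if the coupled $K$-energy is proper modulo automorphisms, and that they are unique up to automorphisms. For tuples of ample line bundles, existence is equivalent to uniform K-polystability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact connected K\"ahler manifold of dimension $n\geq2$, with K\"ahler forms $\theta_0,\dots,\theta_m$ of volumes $V_i=\int_M\theta_i^n$. This paper is about the \emph{coupled cscK equations} of Datar and Pingali \cite{DP}, for K\"ahler metrics $\omega_i\in[\theta_i]$:
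\begin{equation}\label{cc}
\frac{\omega_0^n}{V_0}=\dots=\frac{\omega_m^n}{V_m},\qquad
R(\omega_0)-\tr_{\omega_0}(\omega_1+\dots+\omega_m)=c .
\end{equation}
Here $R$ is the scalar curvature and the constant $c$ is determined by the classes. For $m=0$ this is the cscK equation. If $\sum_{i=0}^m[\theta_i]=2\pi c_1(M)$, it is the coupled K\"ahler--Einstein system of Hultgren and Witt Nystr\"om \cite{HWN}. On surfaces it contains the coupling of scalar curvature to the deformed Hermitian Yang--Mills equation introduced in \cite{SS}.

Datar and Pingali interpreted (\ref{cc}) as a moment map equation and proposed a notion of K-polystability which should decide its solvability. They obtained solutions on small K-polystable deformations of a given solution. Our main goal is to prove the uniform version of this Yau--Tian--Donaldson correspondence, with no restriction on the automorphism group.

\begin{thm}\label{tYTD}
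Suppose $[\theta_i]=2\pi c_1(L_i)$ for ample line bundles $L_0,\dots,L_m$. Then (\ref{cc}) has a solution if and only if $(M,L_0,\dots,L_m)$ is uniformly K-polystable.
\end{thm}

Let us explain the terms. We write $G$ for the connected group of automorphisms generated by the holomorphic vector fields with zeros. A \emph{test configuration} for $(M,L_0,\dots,L_m)$ is a normal compactified test configuration $\cX\to\mathbb P^1$ of $M$, with equivariant relatively semiample $\mathbb Q$-line bundles $\cL_i$ extending $L_i$. Let $K^\na(\cL_0)$ be the non-Archimedean $K$-energy of \cite{BHJ1}, which equals the Donaldson--Futaki invariant if the central fiber is reduced. Put
\begin{equation}\label{Cna}
\begin{split}
\cC_i^\na(\cL_0,\cL_i)&=\frac{\cL_i\cdot\cL_0^n}{L_0^n}-\frac{n}{n+1}\,\frac{L_i\cdot L_0^{n-1}}{(L_0^n)^2}\,\cL_0^{n+1}-\frac{\cL_i^{n+1}}{(n+1)L_i^n},\\
\cM^\na(\cL_0,\dots,\cL_m)&=K^\na(\cL_0)+\sum_{i=1}^m\cC_i^\na(\cL_0,\cL_i).
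\end{split}
\end{equation}
Following Boucksom and Jonsson \cite{BJ}, let $\|\cL_0\|_G$ be the non-Archimedean $d_1$ distance from $(\cX,\cL_0)$ to the set of real product configurations of $(M,L_0)$.

\begin{defn}\label{dK}
The tuple $(M,L_0,\dots,L_m)$ is uniformly K-polystable if $G$ is reductive and there is $\delta>0$ such that $\cM^\na(\cL_0,\dots,\cL_m)\geq\delta\|\cL_0\|_G$ for every test configuration.
\end{defn}

If $G$ is trivial, this amounts to an inequality $\cM^\na\geq\delta\sum_{i=0}^mJ^\na(\cL_i)$; see Remark \ref{rJ}.

Theorem \ref{tYTD} will follow from an analytic criterion which holds in arbitrary K\"ahler classes. Let $\cH_i$ be the space of K\"ahler potentials of $\theta_i$, and write
\[
\theta_{i,\psi}=\theta_i+\ddb\psi,\qquad \mu_i(\psi)=\frac{\theta_{i,\psi}^n}{V_i},\qquad
E_i(\psi)=\frac1{(n+1)V_i}\sum_{k=0}^n\int_M\psi\,\theta_i^k\wedge\theta_{i,\psi}^{n-k}.
\]
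We usually drop the index $0$, and we put $\nu=\mu(0)$. For a smooth closed real $(1,1)$ form $\chi$, with $\underline\chi=n[\chi]\cdot[\theta]^{n-1}/V$, let
\[
J_\chi(\varphi)=\frac1V\sum_{k=0}^{n-1}\int_M\varphi\,\chi\wedge\theta^k\wedge\theta_\varphi^{n-1-k}-\underline\chi E(\varphi),\qquad
H(\varphi)=\int_M\log\frac{\mu(\varphi)}{\nu}\,d\mu(\varphi).
\]
The differential of $J_\chi$ is $(\tr_{\theta_\varphi}\chi-\underline\chi)\mu(\varphi)$, and the $K$-energy is $K=H+J_{-\Ric(\theta)}$. For $1\le i\le m$ define
\[
\cC_i(\varphi,\psi)=J_{\theta_i}(\varphi)+\int_M\psi\,d\mu(\varphi)-E_i(\psi),\qquad
\cR_i(\varphi)=\inf_{\psi\in\cH_i}\cC_i(\varphi,\psi).
\]
The solutions of (\ref{cc}) are the critical points of
\[
\cM(\varphi_0,\dots,\varphi_m)=K(\varphi_0)+\sum_{i=1}^m\cC_i(\varphi_0,\varphi_i).
\]
By Yau's theorem \cite{Yau}, a solution is determined by $\omega_0$. So we minimize over the other variables, and call
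\[
\cK(\varphi)=K(\varphi)+\sum_{i=1}^m\cR_i(\varphi)
\]
the \emph{coupled $K$-energy}. It is defined on the completion $(\cE^1,d_1)$ of $\cH$ described by Darvas \cite{Da}. The group $G$ acts isometrically on $\cE^1$, where $\sigma.\varphi$ is the potential of $\sigma^*\theta_\varphi$ with the same value of $E$. We put
\[
d_{1,G}(\varphi,\psi)=\inf_{\sigma\in G,\ b\in\mathbb R}d_1(\varphi,\sigma.\psi+b).
\]
For a finite energy geodesic ray $\rho$ starting from $0$, we write $\yen[\rho]=\lim_{t\to\infty}\cK(\rho_t)/t$. The limit exists because $\cK$ is convex. The next definition is modeled on \cite{CC3}.

\begin{defn}
We call $\cK$ proper modulo $G$ if it is bounded from below on $\cH$ and tends to $+\infty$ as $d_{1,G}(0,\cdot)\to\infty$. We call the classes $[\theta_0],\dots,[\theta_m]$ geodesic stable if $\yen[\rho]\geq0$ for every finite energy geodesic ray $\rho$ from $0$, with equality only when $d_{1,G}(0,\rho_t)$ is bounded.
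\end{defn}

\begin{thm}\label{tmain}
For arbitrary K\"ahler classes, the following are equivalent.
\begin{enumerate}
\item The system (\ref{cc}) has a smooth solution.
\item There are $\delta,C>0$ such that $\cK\geq\delta\, d_{1,G}(0,\cdot)-C$ on $\cE^1$.
\item $\cK$ is proper modulo $G$.
\item The classes are geodesic stable.
\end{enumerate}
\end{thm}

On the way we describe the set of all solutions.

\begin{thm}\label{tuniq}
The minimizers of $\cK$ on $\cE^1$ are exactly the potentials of the first components $\omega_0$ of smooth solutions to (\ref{cc}). Any two solutions differ by an element of $G$.
\end{thm}

All of these results depend on the following estimate.

\begin{thm}[see Theorem \ref{test}]\label{tintro}
For every $A>0$, the solutions of (\ref{cc}) with $H(\varphi_0)\leq A$ form a compact set of tuples of K\"ahler metrics in the $C^\infty$ topology.
\end{thm}

The idea of the proof is taken from Chen and Cheng \cite{CC3}. They study the equation $R(\omega)=\tr_\omega\beta+c$ for a form $\beta=\beta_0+\ddb f\geq0$ with no pointwise bound. They show that a high power of $e^{-f}$ being integrable is enough to control $F+f$, where $F$ is the logarithm of the volume ratio. In their application $\beta$ is a small multiple of a K\"ahler form moved by an automorphism, and integrability comes from the small coefficient.

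We take instead $\beta=\omega_1+\dots+\omega_m$, which is part of the unknown and is not small. Integrability now has another source: all the $\omega_i$ have the same normalized volume form, so a single entropy bound controls the energies of all the potentials. A further integral estimate for the Monge--Amp\`ere equations then separates $F$ from $f$.

We give two consequences. The first concerns the equations of Schlitzer and Stoppa \cite{SS}, which Scarpa and Stoppa \cite{ScS} use to select representatives of complexified K\"ahler classes.

\begin{cor}\label{csurf}
Let $n=2$ and $\gamma>0$. Let $[\omega]$ be a K\"ahler class and $[B]$ a real $(1,1)$ class with $[B]\cdot[\omega]\neq0$. Let $\vartheta$ be the argument of $\int_M(B+\sqrt{-1}\omega)^2$, and write $\Omega=e^{-\sqrt{-1}\vartheta}(B+\sqrt{-1}\omega)^2$. The system
\begin{equation}\label{dhym}
\im\Omega=0,\qquad R(\omega)-\gamma\,\frac{\re\Omega}{\omega^2}=\mathrm{const}
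\end{equation}
has a solution in these classes if and only if the class
\[
[\theta_1]=\frac{\gamma}{\sin^{2}\vartheta}\big(\sin\vartheta\,[B]-\cos\vartheta\,[\omega]\big)
\]
is K\"ahler and the coupled $K$-energy of $([\omega],[\theta_1])$ is proper modulo $G$. The solution is unique up to $G$.
\end{cor}

The second is an explicit sufficient condition, in the spirit of \cite{LSY}. Let $\alpha_i$ be Tian's $\alpha$-invariant of $[\theta_i]$.

\begin{cor}\label{calpha}
Suppose $\kappa:=1-\frac n{n+1}\sum_{i=1}^m\alpha_i^{-1}>0$. Suppose that for some $0\leq\lambda<\frac{n+1}{n}\kappa\alpha_0$, the classes
\[
[\chi]=\lambda[\theta_0]+\sum_{i=1}^m[\theta_i]-2\pi c_1(M)\qquad\text{and}\qquad \underline\chi[\theta_0]-(n-1)[\chi]
\]
are both K\"ahler. Then (\ref{cc}) has a solution.
\end{cor}

Let us compare with earlier work. For $m=0$, Theorems \ref{tmain}--\ref{tintro} are due to Chen--Cheng \cite{CC2,CC3}, Berman--Berndtsson \cite{BB}, Darvas--Rubinstein \cite{DR} and Berman--Darvas--Lu \cite{BDL2}. The case $m=0$ of Theorem \ref{tYTD} is due to Trusiani \cite{Tr}, after work of Li \cite{Li}, Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ}. We use the preprints \cite{BJ,Tr} for Theorem \ref{tYTD} only.

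In the coupled K\"ahler--Einstein case the system has second order and there is a Ding functional. Existence criteria in that case were found in \cite{HWN}, by Fujita--Hashimoto \cite{FH}, and by Aoi--Nakamura \cite{AN}, who also reduce the problem to a single polarization.

For the general system the closest work is that of Futaki and Shi. They study the slope of its $K$-energy and semistability in \cite{FS1}, and its convexity, coercivity and uniform K-stability in \cite{FS2}. In particular, convexity along tuples of geodesics and the minimizing property of solutions can be found in \cite{FS2}; we include short proofs in our notation. The main new point here is the construction of smooth solutions from properness or stability. To our knowledge, for $m\geq1$ this was previously available only near a known solution or when the system reduces to a simpler one.

We do not claim that K-polystability without uniformity implies existence. Our method also leaves the following open.

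\begin{q}
Does Corollary \ref{csurf} have an analogue for $n\geq3$? In that case the coupling term is no longer the trace of a closed $(1,1)$ form.
\end{q}

The paper is arranged as follows.

Section 2 contains the a priori estimates.

In section 3, we run a continuity method, prove Theorem \ref{tuniq}, and show that existence implies properness.

In section 4, we complete the proof of Theorem \ref{tmain} and deduce the two corollaries.

In section 5, we compute $\yen$ along test configurations and prove Theorem \ref{tYTD}.

The appendix establishes the continuity and convexity of the coupling terms.

\section{Scalar curvature equations coupled with Monge--Amp\`ere equations}

For the continuity method we need an extra twisting form. Let $\chi\geq0$ be a smooth closed $(1,1)$ form, write $\omega_i=\theta_{i,\varphi_i}$, and consider
\begin{align}
\label{e1}&\mu_i(\varphi_i)=e^F\nu,\qquad 0\leq i\leq m,\\
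\label{e2}&R(\omega_0)-\tr_{\omega_0}(\chi+\omega_1+\dots+\omega_m)=c_\chi ,
\end{align}
where $c_\chi=c-\underline\chi$.

\begin{thm}\label{test}
Let $\chi\geq0$ range over a bounded subset of $C^\infty$, and let $A>0$. Then the smooth solutions of (\ref{e1}), (\ref{e2}) with $\sup_M\varphi_i=0$ and $H(\varphi_0)\leq A$ satisfy uniform estimates
\[
\|\varphi_i\|_{C^k}\leq C_k,\qquad \omega_i\geq C^{-1}\theta_i,\qquad 0\le i\le m,\quad k\geq0 .
\]
\end{thm}

In this section constants depend only on these data and on the exponents shown. The Laplacian $\Delta$ and unlabeled norms refer to $\theta=\theta_0$, and $\Delta_i$ is the Laplacian of $\omega_i$. We will use the following result.

\begin{thm}[Chen--Cheng {\cite[Theorem 2.3]{CC3}}]\label{tCC}
Let $\varphi\in\cH$ satisfy $\mu(\varphi)=e^F\nu$ and $R(\theta_\varphi)=\tr_{\theta_\varphi}\beta+c'$, where $c'$ is a constant, $\beta=\beta_0+\ddb f\geq0$ is smooth and $\sup_Mf=0$. There is $\kappa_n$, depending only on $n$, such that for $p_0\geq\kappa_n$ and $1\le p<p_0$,
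\[
\|F+f\|_{W^{1,2p}}+\|n+\Delta\varphi\|_{L^p}\leq C .
\]
The constant depends only on $\theta$, $p$, $p_0$ and upper bounds for $H(\varphi)$, $\int_Me^{-p_0f}d\nu$, $|c'|$ and $\max_M|\beta_0|$.
\end{thm}

\subsection{Boundedness of $F$ and of the potentials}
We recall three inequalities. Jensen's inequality gives
\begin{equation}\label{jensen}
\int_Mg\,d\mu(\varphi)\leq H(\varphi)+\log\int_Me^g\,d\nu .
\end{equation}
Combined with the definition of $\alpha_i>0$ in \cite{Ti}, it shows that for $0<a<\alpha_i$ and every $\theta_i$-psh function $\psi$,
\begin{equation}\label{tian}
a\int_M(\sup_M\psi-\psi)\,d\mu(\varphi)\leq H(\varphi)+C_a .
\end{equation}
Finally, the $\theta_i$-psh functions with $\psi\leq0$ and $E_i(\psi)\geq-A'$ form an $L^1$ compact set with zero Lelong numbers. By the uniform version of Skoda's theorem (see \cite[\S1]{BBEGZ}) they satisfy
\begin{equation}\label{skoda}
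\int_Me^{-p\psi}d\nu\leq C(p,A')\qquad\text{for every }p<\infty .
\end{equation}

\begin{lem}\label{lC0}
The function $w=F+\varphi_1+\dots+\varphi_m$ is bounded in $W^{1,p}$ for every $p<\infty$. Moreover $F,\varphi_0,\dots,\varphi_m$ are uniformly bounded.
\end{lem}

\begin{proof}
Since $\mu_i(\varphi_i)=\mu(\varphi_0)$, concavity of $E_i$ and (\ref{tian}) give
\[
E_i(\varphi_i)\geq\int_M\varphi_i\,d\mu_i(\varphi_i)\geq-C .
\]
Let $h=\varphi_1+\dots+\varphi_m$ and $f=h-\sup_Mh$. We have $-C\leq\int_Mh\,d\nu\leq\sup_Mh\leq0$. By (\ref{skoda}) and H\"older's inequality, $\int_Me^{-p_0f}d\nu\leq C(p_0)$ for every $p_0$. Equation (\ref{e2}) has the form required in Theorem \ref{tCC}, with
\[
\beta=\chi+\sum_{i=1}^m\omega_i\geq0,\qquad \beta_0=\chi+\sum_{i=1}^m\theta_i .
\]
This proves the first assertion, and in particular $|w|\leq C$. Hence $e^F\leq Ce^{-h}$ is bounded in $L^2$. Ko{\l}odziej's estimate \cite{Ko}, applied to each equation in (\ref{e1}), bounds all the $\varphi_i$. Then $F=w-h$ is bounded too.
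\end{proof}

\subsection{$W^{2,p}$ estimate}
So far we control the gradient of $w$ but not that of $F$. To pass from one to the other we estimate $\varphi_1,\dots,\varphi_m$ simultaneously.

\begin{prop}\label{pW2}
For $1\leq i\leq m$ and every $q<\infty$, we have $\|\varphi_i\|_{W^{2,q}}\leq C_q$.
\end{prop}

\begin{proof}
Put $\tau_i=\tr_\theta\omega_i$, $\tau=\tau_1+\dots+\tau_m$ and $\eps=\frac1{n-1}$. Since $F$ is bounded, elementary inequalities between the eigenvalues give
\begin{equation}\label{eig}
\tau_i\geq C^{-1},\qquad \tr_{\omega_i}\theta\geq C^{-1}\tau_i^{\eps}.
\end{equation}
The Aubin--Yau inequality \cite{Yau} states that
\[
\Delta_i\log\tau_i\geq-\frac{\tr_\theta\Ric(\omega_i)}{\tau_i}-C_1\tr_{\omega_i}\theta ,
\]
with $C_1$ depending on the curvature of $\theta$. By (\ref{e1}) we have $\Ric(\omega_i)=\Ric(\theta)-\ddb F$. Also $\Delta\varphi_j\leq\tau_j$. Therefore
\[
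-\tr_\theta\Ric(\omega_i)=\Delta F-R(\theta)\geq\Delta w-\tau-C .
\]
Choose $b$ with $b\theta_i\geq(C_1+1)\theta$, and let $v=e^{-b\varphi_i}\tau_i$, which is comparable to $\tau_i$. Using $\Delta_i\varphi_i=n-\tr_{\omega_i}\theta_i$ and (\ref{eig}), we find
\begin{equation}\label{AY}
\Delta_iv\geq v\,\Delta_i\log v\geq e^{-b\varphi_i}\Delta w+C^{-1}\tau_i^{1+\eps}-C\tau .
\end{equation}
The other metrics enter (\ref{AY}) only through $\tau$, which has lower order than the positive term.

Let $p\geq1$; from now on constants may depend on $p$. Multiply (\ref{AY}) by $v^p$ and integrate against $e^F\nu=\omega_i^n/V_i$:
\begin{equation}\label{int1}
\begin{split}
p\int_Mv^{p-1}|\partial v|^2_{\omega_i}e^Fd\nu&+\frac1C\int_M\tau_i^{p+1+\eps}d\nu\\
&\leq C\int_M\tau^{p+1}d\nu-\int_Mv^pe^{F-b\varphi_i}\Delta w\,d\nu .
\end{split}
\end{equation}
In the last term we integrate by parts with respect to $\theta$. We have $|\partial v|\leq\tau_i^{1/2}|\partial v|_{\omega_i}$ and $F=w-\sum_{j\geq1}\varphi_j$. So this term, with its sign, is at most
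\[
\begin{split}
&C\int_Mv^{p-1}\tau_i^{1/2}|\partial v|_{\omega_i}|\partial w|\,d\nu+C\int_Mv^p|\partial w|\Big(|\partial w|+\sum_{j\geq1}|\partial\varphi_j|\Big)d\nu\\
&\leq p\int_Mv^{p-1}|\partial v|^2_{\omega_i}e^Fd\nu+C\int_M\tau^p|\partial w|\Big(|\partial w|+\sum_{j\geq1}|\partial\varphi_j|\Big)d\nu .
\end{split}
\]
Set $q=p+1+\eps$. Insert this in (\ref{int1}), sum over $i$, and apply H\"older's inequality:
\[
\|\tau\|_{L^q}^q\leq C\|\tau\|_{L^q}^{p}\Big(\|\tau\|_{L^q}+\|\partial w\|^2_{L^{2q/(1+\eps)}}+\|\partial w\|_{L^{q/\eps}}\sum_{j\geq1}\|\partial\varphi_j\|_{L^q}\Big).
\]
The norms of $\partial w$ are bounded by Lemma \ref{lC0}. Since $|\varphi_j|+|\Delta\varphi_j|\leq C\tau$, the $L^q$ estimate for $\Delta$ gives $\|\varphi_j\|_{W^{2,q}}\leq C\|\tau\|_{L^q}$. As $\tau\geq C^{-1}$, we arrive at
\[
\|\tau\|_{L^q}^{p+1+\eps}\leq C\|\tau\|_{L^q}^{p+1}.
\]
Thus $\|\tau\|_{L^q}\leq C$, and $p$ was arbitrary.
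\end{proof}

\subsection{Higher order estimates}
\begin{proof}[Proof of Theorem \ref{test}]
By Lemma \ref{lC0} and Proposition \ref{pW2}, $F$ is bounded in $W^{1,p}$ for every $p$. Chen and He \cite[Theorem 1.1]{CH} proved that for $p>2n$, a $W^{1,p}$ bound on the logarithm of the Monge--Amp\`ere density gives a $W^{3,p}$ bound on the normalized potential. Hence $\varphi_0,\dots,\varphi_m$ are bounded in $C^{2,\gamma}$ for $0<\gamma<1$. Together with the lower bound for $F$, this gives $\omega_i\geq C^{-1}\theta_i$.

Equation (\ref{e2}) can be written as
\[
\Delta_0w=\tr_{\omega_0}\big(\Ric(\theta)-\beta_0\big)-c_\chi .
\]
Suppose all the $\varphi_i$ are bounded in $C^{k,\gamma}$, with $k\geq2$. Schauder's estimate bounds $w$, and hence $F$, in $C^{k,\gamma}$. Differentiating (\ref{e1}) once and applying Schauder's estimate again, we bound all the $\varphi_i$ in $C^{k+1,\gamma}$. The theorem follows by induction.
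\end{proof}

The same bootstrap shows that $C^{4,\gamma}$ solutions are smooth.

\section{Uniqueness and properness for general automorphism group}

In this section we prove Theorem \ref{tuniq} and the implication $(1)\Rightarrow(2)$ of Theorem \ref{tmain}. Let
\[
I(\varphi,\varphi')=\int_M(\varphi-\varphi')\,\big(d\mu(\varphi')-d\mu(\varphi)\big),\qquad I(\varphi)=I(\varphi,0),
\]
and define $I_i$ in the same way using $\theta_i$. Geodesics in $\cE^1$ always mean finite energy geodesics. We use the following known facts.
\begin{itemize}
\item[(P1)] $K$ is lower semicontinuous on $\cE^1$ and convex along geodesics. Every $\varphi\in\cE^1$ is a $d_1$ limit of potentials $\varphi^j\in\cH$ with $K(\varphi^j)\to K(\varphi)$. If $\chi\geq0$, then $J_\chi$ is convex along geodesics \cite{BB,BDL1}.
\item[(P2)] The sets $\{d_1(0,\cdot)\leq A,\ H\leq A\}$ are $d_1$ compact \cite[Theorem 2.17]{BBEGZ}.
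\item[(P3)] The $d_1$ distance between two geodesics is a convex function of time. In particular geodesics depend continuously on their endpoints \cite{BDL1}, \cite[Appendix]{CC3}.
\item[(P4)] $I$ satisfies the triangle inequality up to a constant factor, and $I(\varphi,\varphi')=0$ only if $\varphi-\varphi'$ is constant \cite[\S1]{BBEGZ}. One has $0\le I\leq Cd_1$ and $\inf_{b\in\mathbb R}d_1(b,\varphi)\leq C(1+I(\varphi))$ \cite{Da,DR}.
\item[(P5)] For $\eta\in\cH$, the functional $\mathcal J_\eta=J_{\theta_\eta}-J_{\theta_\eta}(\eta)$ is Aubin's $I-J$ with base point $\eta$. Thus $\frac1{n+1}I(\cdot,\eta)\leq\mathcal J_\eta\leq\frac n{n+1}I(\cdot,\eta)$.
\end{itemize}

The proof of the next proposition is postponed to the appendix.

\begin{prop}\label{pcoup}
Let $a=2^{-n}$ and $1\leq i\leq m$.
\begin{enumerate}
\item $\cC_i(\varphi,\psi)\geq C^{-1}I_i(\psi)-C(1+I(\varphi))$ for $\varphi\in\cE^1$ and $\psi\in\cH_i$.
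\item If $\mathcal F$ is one of the functionals $J_\chi$, $\cR_i$, then $|\mathcal F|\leq C(1+I)$ and
\[
|\mathcal F(\varphi)-\mathcal F(\varphi')|\leq C\,d_1(\varphi,\varphi')^a\big(1+d_1(0,\varphi)+d_1(0,\varphi')\big)^{1-a}.
\]
\item $\cC_i(\varphi_t,\psi_t)$ is convex in $t$ when $\varphi_t,\psi_t$ are bounded geodesics for $\theta_0,\theta_i$. The functional $\cR_i$ is convex along geodesics in $\cE^1$.
\end{enumerate}
\end{prop}

Consequently (P1) remains true with $\cK$ in place of $K$, and
\begin{equation}\label{KH}
|\cK(\varphi)-H(\varphi)|\leq C(1+I(\varphi))\qquad\text{whenever }H(\varphi)<\infty .
\end{equation}
For $\varphi\in\cH$, concavity of $E_i$ shows that the infimum defining $\cR_i(\varphi)$ is attained at the solution of $\mu_i(\psi)=\mu(\varphi)$.

\begin{lem}\label{lmin}
If $(\varphi_0,\dots,\varphi_m)$ is a smooth solution of (\ref{e1}), (\ref{e2}), then $\varphi_0$ minimizes $\cK+J_\chi$ on $\cE^1$.
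\end{lem}

\begin{proof}
By (P1), it suffices to show that the solution minimizes $\cM+J_\chi$ among smooth tuples. A change of reference forms changes this functional by a constant, so we may assume that all $\varphi_i$ are zero. Then $\mu_i(0)=\nu$.

Join $0$ to a given point of $\cH_i$ by the geodesic $u_{i,t}$, which is $C^1$ in $(x,t)$ by \cite{Ch}. Along this tuple $\cM+J_\chi$ is convex. As $t\to0$, the quotient $u_{i,t}/t$ converges uniformly to a continuous function $\dot u_i$, and the powers of $\theta_{i,u_{i,t}}$ converge weakly to those of $\theta_i$. The defining formulas therefore give
\[
\frac{d}{dt}\Big|_{t=0^+}\Big(J_\chi(u_{0,t})+\sum_{i\geq1}\cC_i(u_{0,t},u_{i,t})\Big)=\int_M\dot u_0\,(\tr_\theta\beta-\underline\beta)\,d\nu,\qquad\beta=\chi+\sum_{i\geq1}\theta_i .
\]
By \cite[Lemma 3.5]{BB}, the right derivative of $K(u_{0,t})$ at $0$ is at least $\int_M\dot u_0(\underline R-R(\theta))\,d\nu$, where $\underline R$ is the average scalar curvature. The two integrals add up to zero by (\ref{e2}). So the convex function has nonnegative initial slope.
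\end{proof}

Next we linearize. The differential of $\cM+J_\chi$ is the tuple of densities
\[
\mathcal S_0=\Big(\tr_{\omega_0}\Big(\chi+\sum_{i\geq1}\omega_i\Big)-R(\omega_0)+c_\chi\Big)\mu(\varphi_0),\qquad
\mathcal S_i=\mu(\varphi_0)-\mu_i(\varphi_i).
\]
We view $\mathcal S$ as a smooth map from an open subset of $(C^{4,\gamma}/\mathbb R)^{m+1}$ to $C^{0,\gamma}_0\times(C_0^{2,\gamma})^m$, where the subscript indicates total mass zero.

\begin{lem}\label{llin}
At a solution, the derivative $D\mathcal S$ is Fredholm of index zero. If $\chi>0$ it is invertible. If $\chi=0$ and $u=(u_0,\dots,u_m)$ is in its kernel, then the vector fields $\xi_i=\nabla^{1,0}_{\omega_i}u_i$ are all equal to one holomorphic vector field $\xi_u$.
\end{lem}

\begin{proof}
Let $\mu$ be the common normalized volume form. Up to a compact operator, $D\mathcal S$ sends $u$ to the tuple with entries $(\Delta_0^2u_0)\mu$ and $(\Delta_0u_0-\Delta_iu_i)\mu$. This triangular operator is invertible, which gives the first claim.

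The pairing $Q(u)=\langle D\mathcal S(u),u\rangle$ is the second derivative of $\cM+J_\chi$ in the direction $u$. Its part quadratic in $u_0$ is the Hessian of $K+J_\beta$ at a critical point, with $\beta=\chi+\sum_{i\geq1}\omega_i$ held fixed. By the standard formula for the twisted $K$-energy \cite{St}, this part is $\int_M(|\bar\partial\xi_0|^2_{\omega_0}+|\xi_0|^2_\beta)d\mu$. The remaining terms are, for each $i\geq1$,
\[
2\int_Mu_i\Delta_0u_0\,d\mu-\int_Mu_i\Delta_iu_i\,d\mu=\int_M\big(-2\re\langle\xi_0,\xi_i\rangle_{\omega_i}+|\xi_i|^2_{\omega_i}\big)d\mu .
\]
Here we used $\langle\xi_0,\xi_i\rangle_{\omega_i}=\partial u_i(\xi_0)$. The squares can now be completed:
\[
Q(u)=\int_M\Big(|\bar\partial\xi_0|^2_{\omega_0}+|\xi_0|^2_\chi+\sum_{i=1}^m|\xi_0-\xi_i|^2_{\omega_i}\Big)d\mu .
\]
Since $Q$ vanishes on the kernel, both remaining claims follow.
\end{proof}

\begin{prop}\label{ptwist}
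Suppose $\cK$ is bounded from below. Then (\ref{e1}), (\ref{e2}) has a smooth solution for $\chi=s\theta_\eta$, for every $s>0$ and $\eta\in\cH$.
\end{prop}

\begin{proof}
We first find one such $\chi$ for which there is a solution. Take $\varphi_0=0$ and solve $\mu_i(\varphi_i)=\nu$. Choose a smooth function $h$ such that $R(\theta)-\tr_\theta\sum_{i\geq1}\omega_i-\Delta h$ is constant. For large $s_0$ the form $\chi_0=s_0\theta+\ddb h$ is K\"ahler, and our tuple solves the system twisted by $\chi_0$.

Let $\chi_t=(1-t)\chi_0+t\chi$ for $0\leq t\leq1$. We can write $\chi_t=s_t\theta_{\eta_t}$, with $s_t>0$ and $\eta_t\in\cH$ depending smoothly on $t$. The set of $t$ for which the system is solvable is open by Lemma \ref{llin}. If $\varphi$ is the first component of a solution at time $t$, Lemma \ref{lmin} gives
\[
\cK(\varphi)+s_t\mathcal J_{\eta_t}(\varphi)\leq\cK(\eta_t)\leq C .
\]
Both terms on the left are bounded from below, so both are bounded. By (P4) and (P5), $I(\varphi)\leq C$, and then $H(\varphi)\leq C$ by (\ref{KH}). Theorem \ref{test} shows that the set is closed.
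\end{proof}

We can now prove Theorem \ref{tuniq}. The first step follows the scheme of \cite{BDL2,CC2}.

\begin{proof}[Proof of Theorem \ref{tuniq}]
\emph{Step 1: minimizers are smooth.} Solutions give minimizers by Lemma \ref{lmin}. Conversely, let $\varphi_*\in\cE^1$ minimize $\cK$. Choose $\eta_j\in\cH$ converging to $\varphi_*$ in $d_1$. Choose $s_j>0$ so small that $s_j\theta_{\eta_j}\to0$ in $C^\infty$. Let $\varphi^j$ be the first component of the solution given by Proposition \ref{ptwist} for this twisting form. Lemma \ref{lmin} yields
\[
\cK(\varphi^j)+s_j\mathcal J_{\eta_j}(\varphi^j)\leq\cK(\varphi_*)+s_j\mathcal J_{\eta_j}(\varphi_*)\leq\cK(\varphi^j)+s_j\mathcal J_{\eta_j}(\varphi_*).
\]
Hence $\mathcal J_{\eta_j}(\varphi^j)\leq\mathcal J_{\eta_j}(\varphi_*)\to0$, and $\cK(\varphi^j)$ is bounded. By (P4) and (P5), $I(\varphi^j,\varphi_*)\to0$. By (\ref{KH}) the entropies are bounded. After normalization, Theorem \ref{test} gives a subsequence converging smoothly to a solution of (\ref{cc}). Its first component $\varphi$ satisfies $I(\varphi,\varphi_*)=0$, so $\varphi_*-\varphi$ is constant.

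\emph{Step 2: nearby solutions lie in one orbit.} Fix a solution, take it as the origin, and let $N$ be the kernel of $D\mathcal S$. For $u\in N$ the holomorphic field $\xi_u$ has zeros, and the Lie derivative of $\omega_i$ along $\re\xi_u$ is $\ddb u_i$. Let $\Gamma(u)$ be the tuple of potentials of the forms $\exp(\re\xi_u)^*\omega_i$. Then $\mathcal S(\Gamma(u))=0$, and the derivative of $\Gamma$ at $0$ is the inclusion of $N$.

Let $P$ be a continuous projection onto $N$. The derivative of $(\mathcal S,P)$ at $0$ is injective with closed range, so $(\mathcal S,P)$ is injective near $0$. Also $P\circ\Gamma$ is a local diffeomorphism of $N$. Hence every solution close to $0$ in $C^{4,\gamma}$ equals some $\Gamma(u)$.

\emph{Step 3: there is only one orbit.} The set $Z\subset\cE^1$ of minimizers is connected, because $\cK$ is convex. It is preserved by $G$ and by adding constants. By (\ref{KH}) the entropy is locally bounded on $Z$. So by Theorem \ref{test}, $d_1$ convergence in $Z$ implies smooth convergence of the corresponding tuples of metrics. Step 2 now shows that each orbit of $G\times\mathbb R$ is open in $Z$. Therefore $Z$ is empty or a single orbit.
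\end{proof}

The next corollary is the usual Matsushima--Lichnerowicz statement (cf.\ \cite{DP}).

\begin{cor}\label{cred}
If (\ref{cc}) has a solution, then $G$ is reductive.
\end{cor}

\begin{proof}
A holomorphic vector field $\xi$ with zeros equals $\nabla^{1,0}_{\omega_i}h_i$ for some complex valued functions $h_i$. The flows of $\re\xi$ and $\im\xi$ preserve the set of solutions. So $u=(\re h_i)$ and $u'=(\im h_i)$ belong to $N$, and $\xi=\xi_u+\sqrt{-1}\xi_{u'}$. The fields $\im\xi_u$ and $\im\xi_{u'}$ are Killing for $\omega_0$. Thus the Lie algebra of the linear algebraic group $G$ is spanned over $\mathbb C$ by that of a compact subgroup.
\end{proof}

We will use the following observation from \cite[\S4]{CC3}. If $d_1(\varphi,\psi)\leq d_{1,G}(\varphi,\psi)+1$ and $\rho$ is the unit speed geodesic from $\varphi$ to $\psi$, then
\begin{equation}\label{away}
d_{1,G}(\varphi,\rho_t)\geq d_{1,G}(\varphi,\psi)-d_1(\rho_t,\psi)\geq t-1 .
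\end{equation}
We also need the behavior of $\cK$ under $G$. The differential of $\cM$ is invariant under $G$, so $\sigma\in G$ changes $\cM$ by a constant $\ell(\sigma)$, and $\ell:G\to\mathbb R$ is a continuous homomorphism. Minimizing over $\varphi_1,\dots,\varphi_m$ and using (P1), we get
\begin{equation}\label{char}
\cK(\sigma.\varphi+b)=\cK(\varphi)+\ell(\sigma),\qquad\varphi\in\cE^1,\quad b\in\mathbb R .
\end{equation}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem \ref{tmain}]
This is the argument of \cite{DR}. Let $\varphi_*$ be the first component of a solution. Since $\cK$ is bounded from below, $\ell=0$. Consider the closed set
\[
\Sigma=\{\varphi\in\cE^1:\ d_1(\varphi_*,\varphi)=2,\ d_{1,G}(\varphi_*,\varphi)\geq1\}.
\]
It contains no minimizer, by Theorem \ref{tuniq}. By (P2), (\ref{KH}) and lower semicontinuity, there is $\delta>0$ with $\cK\geq\cK(\varphi_*)+2\delta$ on $\Sigma$.

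Suppose $d_{1,G}(\varphi_*,\varphi)\geq2$. After moving $\varphi$ in its orbit we may assume $d_1(\varphi_*,\varphi)\leq d_{1,G}(\varphi_*,\varphi)+1$. By (\ref{away}), the unit speed geodesic from $\varphi_*$ to $\varphi$ lies in $\Sigma$ at time $2$. Convexity gives $\cK(\varphi)\geq\cK(\varphi_*)+\delta\,d_{1,G}(\varphi_*,\varphi)$, and (2) follows.
\end{proof}

\section{Geodesic stability and existence of coupled cscK metrics}

The implication $(2)\Rightarrow(3)$ in Theorem \ref{tmain} is clear. If (3) holds, then by (P1) the same properness holds on $\cE^1$. In particular $\yen\geq0$. If $\yen[\rho]=0$, the convex function $\cK(\rho_t)$ is bounded from above, so $d_{1,G}(0,\rho_t)$ is bounded. This proves $(3)\Rightarrow(4)$. The remaining implication $(4)\Rightarrow(1)$ is contained in the following statement, whose proof follows \cite[\S4]{CC3}.

\begin{prop}\label{pray}
Suppose (\ref{cc}) has no solution. Then there is a unit speed geodesic ray $\rho$ from $0$ such that either $\yen[\rho]<0$, or $\yen[\rho]\leq0$ and $d_{1,G}(0,\rho_t)\geq t-1$ for all $t$.
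\end{prop}

\begin{proof}
We begin with a general remark. Suppose $T_j=d_1(0,\varphi^j)\to\infty$ and $\limsup_j\cK(\varphi^j)/T_j\leq r$ for a real number $r$. Let $\rho^j$ be the unit speed geodesic from $0$ to $\varphi^j$. By convexity,
\[
\limsup_j\cK(\rho^j_t)\leq\cK(0)+rt\qquad\text{for each }t .
\]
By (\ref{KH}), (P2) and the Arzel\`a--Ascoli theorem, a subsequence of $\rho^j$ converges pointwise in $d_1$. The limit $\rho$ is a unit speed geodesic ray by (P3), and $\yen[\rho]\leq r$ by lower semicontinuity.

Suppose first that the homomorphism $\ell$ in (\ref{char}) is nonzero. Choose $\sigma$ with $\ell(\sigma)<0$ and let $\varphi^j=\sigma^j.0$. Then $\cK(\varphi^j)=\cK(0)+j\ell(\sigma)$. The triangle inequality gives $T_j\leq jT_1$, and (\ref{KH}) forces $T_j\to\infty$. So the remark applies with $r=\ell(\sigma)/T_1<0$.

Now suppose $\ell=0$. Choose $\varphi^j$ with $\cK(\varphi^j)$ decreasing to $\inf\cK\in[-\infty,\infty)$. By (\ref{char}) we may assume $T_j\leq d_{1,G}(0,\varphi^j)+1$. If $T_j$ had a bounded subsequence, then (\ref{KH}) and (P2) would produce a minimizer, and Theorem \ref{tuniq} would produce a solution. So $T_j\to\infty$. We apply the remark with $r=0$, and (\ref{away}) passes to the limit.
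\end{proof}

This completes the proof of Theorem \ref{tmain}.

\begin{proof}[Proof of Corollary \ref{csurf}]
We use the reduction of \cite{JY,SS}. For $\zeta=\sin\vartheta\,B-\cos\vartheta\,\omega$ one computes
\[
\zeta^2-\omega^2=-\sin\vartheta\,\im\Omega .
\]
Here $\sin\vartheta\neq0$ because $[B]\cdot[\omega]\neq0$. Thus $[\zeta]^2=[\omega]^2$, and the first equation of (\ref{dhym}) says that $\zeta^2=\omega^2$. When it holds, we have $\sin\vartheta\re\Omega=2B\wedge\omega$, that is,
\[
\frac{\re\Omega}{\omega^2}=\frac{\tr_\omega\zeta+2\cos\vartheta}{\sin^2\vartheta}.
\]
The form $\zeta$ is then definite. If it were negative, we would have $\tr_\omega\zeta\leq-2$, contradicting $\int_M\re\Omega>0$. So $\zeta$ is K\"ahler, and (\ref{dhym}) is equivalent to (\ref{cc}) with $\omega_0=\omega$ and $\omega_1=\gamma\zeta/\sin^{2}\vartheta$. Now apply Theorems \ref{tmain} and \ref{tuniq}.
\end{proof}

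\begin{proof}[Proof of Corollary \ref{calpha}]
Choose $a_i<\alpha_i$ so close to $\alpha_i$ that $\kappa'=1-\frac n{n+1}\sum_{i\geq1}a_i^{-1}$ satisfies $\kappa'a_0>\frac{n}{n+1}\lambda$. Let $\varphi\in\cH$, and let $\mu_i(\psi)=\mu(\varphi)$ with $\sup_M\psi=0$. By (P5) for $\theta_i$ and (\ref{tian}),
\[
E_i(\psi)-\int_M\psi\,d\mu(\varphi)\leq\frac n{n+1}I_i(\psi)\leq\frac{n}{(n+1)a_i}H(\varphi)+C .
\]
Similarly $H\geq a_0I-C$ and $J_\theta\leq\frac n{n+1}I$. The functionals $J$ of cohomologous forms differ by a bounded amount. Hence
\[
\cK\geq\kappa'H-\lambda J_\theta+J_\chi-C\geq\Big(\kappa'a_0-\frac{n\lambda}{n+1}\Big)I+J_\chi-C ,
\]
where we take $\chi$ to be K\"ahler. By Weinkove \cite{We}, $J_\chi$ is bounded from below when $\underline\chi[\theta]-(n-1)[\chi]$ is K\"ahler. So $\cK$ is proper by (P4).
\end{proof}

\section{Uniform K-polystability and existence of coupled cscK metrics}

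In this section $[\theta_i]=2\pi c_1(L_i)$. A family of potentials $\psi_t$, $t>0$, is identified with a rotation invariant function on $M\times\{0<|z|<1\}$ by $t=-\log|z|^2$. For geodesic rays from $0$ we put $d_{\rm rad}(\rho,\rho')=\lim_{t\to\infty} d_1(\rho_t,\rho'_t)/t$. We need the following known results.
\begin{itemize}
\item[(N1)] A test configuration $(\cX,\cL_0)$ determines a geodesic ray $\rho$ from $0$, which extends to a locally bounded psh metric on $\cL_0$ over the unit disc \cite{Be}. We call such rays \emph{algebraic}. They satisfy $K(\rho_t)/t\to K^\na(\cL_0)$ \cite{Li}, \cite[Theorem C]{BJ}.
\item[(N2)] If $\varphi_t$ and $\psi_t$ extend to locally bounded psh metrics on $\cL_0$ and $\cL_i$, then $\cC_i(\varphi_t,\psi_t)/t\to\cC_i^\na(\cL_0,\cL_i)$. For smooth metrics this is the slope formula for Deligne pairings \cite[\S3]{BHJ2}, applied to the three terms in (\ref{Cna}). A bounded change of the potentials changes $\cC_i$ by a bounded amount.
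\item[(N3)] A geodesic ray from $0$ along which $K$ has finite slope is a $d_{\rm rad}$ limit of algebraic rays, in such a way that the slopes of $K$ converge. Indeed, by \cite[Theorem C]{BJ} the ray comes from a non-Archimedean potential of finite energy, and the slope is its non-Archimedean $K$-energy. The approximation is then \cite[Corollary A]{Tr}.
\item[(N4)] If $G$ is reductive, then for every geodesic ray the limit $\|\rho\|_G=\lim_{t\to\infty} d_{1,G}(0,\rho_t)/t$ exists. It equals the $d_{\rm rad}$ distance from $\rho$ to the rays of real product configurations. In particular $\|\rho\|_G=\|\cL_0\|_G$ for an algebraic ray \cite{BJ}.
\end{itemize}

It remains to compute the slope of the terms $\cR_i$. These are defined by an infimum over all potentials, and we have to show that test configurations suffice.

\begin{prop}\label{pslope}
Let $\rho$ be the ray of $(\cX,\cL_0)$. Then for $1\leq i\leq m$,
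\[
\lim_{t\to\infty}\frac{\cR_i(\rho_t)}t=\inf_{\cL_i}\cC_i^\na(\cL_0,\cL_i),
\]
where $\cL_i$ ranges over the semiample test configurations for $L_i$ whose total space dominates $\cX$. Consequently
\begin{equation}\label{yen}
\yen[\rho]=\inf_{\cL_1,\dots,\cL_m}\cM^\na(\cL_0,\dots,\cL_m).
\end{equation}
\end{prop}

We first show how this gives the main theorem.

\begin{proof}[Proof of Theorem \ref{tYTD}]
Suppose a solution exists. Then $G$ is reductive by Corollary \ref{cred}. Given a test configuration, let $\rho$ be the ray of $\cL_0$. By (\ref{yen}), Theorem \ref{tmain}(2) and (N4),
\[
\cM^\na(\cL_0,\dots,\cL_m)\geq\yen[\rho]\geq\delta\|\cL_0\|_G .
\]

Conversely, assume uniform K-polystability. By (\ref{yen}) and (N4), the inequality
\begin{equation}\label{unif}
\yen[\rho]\geq\delta\|\rho\|_G
\end{equation}
holds for algebraic rays. By Proposition \ref{pcoup}(2), the slope of each $\cR_i$ is finite and continuous with respect to $d_{\rm rad}$. The same is true of $\|\cdot\|_G$. So (N3) extends (\ref{unif}) to all rays along which $K$ has finite slope. For the other rays $\yen=+\infty$. Thus (\ref{unif}) always holds, and it excludes both alternatives of Proposition \ref{pray}.
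\end{proof}

The proof of Proposition \ref{pslope} uses approximation by multiplier ideals as in \cite{BBJ}. The error is controlled by the entropy, a device which also appears in \cite{Li}.

\begin{proof}[Proof of Proposition \ref{pslope}]
Let $r$ be the limit on the left, which exists and is finite by Proposition \ref{pcoup}. A smooth semipositive metric on $\cL_i$ gives competitors for $\cR_i(\rho_t)$. So $r\leq\cC_i^\na(\cL_0,\cL_i)$ by (N2). For the opposite inequality, note first that (N1), convexity of $K$ and Proposition \ref{pcoup}(2) give
\begin{equation}\label{lin}
H(\rho_t)+I(\rho_t)\leq C(1+t).
\end{equation}

\emph{Step 1: a psh family of competitors.} For each integer $T\geq1$ choose $\psi^T\in\cH_i$ with $\sup_M\psi^T=0$ and $\cC_i(\rho_T,\psi^T)\leq\cR_i(\rho_T)+1$. Proposition \ref{pcoup}(1) gives $I_i(\psi^T)\leq CT$, and hence $E_i(\psi^T)\geq-CT$. Let $\psi^T_t$, $0\leq t\leq T$, be the geodesic from $0$ to $\psi^T$. It is pointwise convex in $t$, and $E_i$ is affine along it. Using also Proposition \ref{pcoup}(3) and $\cC_i(0,0)=0$, we obtain
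\[
\psi_t^T\leq0,\qquad E_i(\psi^T_t)\geq-Ct,\qquad\cC_i(\rho_t,\psi_t^T)\leq\frac tT\big(\cR_i(\rho_T)+1\big).
\]
Along a subsequence, these functions converge in $L^1_{\rm loc}$ on $M\times\{0<|z|<1\}$ to a rotation invariant $\theta_i$-psh function $\Psi\leq0$. We may also assume that for almost every $t$, $\psi^T_t$ converges in $L^1(M)$ to the slice $\psi_t$ of $\Psi$.

Fix such a $t$. Upper semicontinuity of $E_i$ gives $E_i(\psi_t)\geq\limsup_T E_i(\psi_t^T)$. By (\ref{skoda}), $\int_Me^{p|\psi_t^T-\psi_t|}d\nu\to1$ for every $p$. So (\ref{jensen}) gives
\[
\limsup_T\int_M|\psi_t^T-\psi_t|\,d\mu(\rho_t)\leq\frac{H(\rho_t)}p\qquad\text{for every }p .
\]
Hence for almost every $t$,
\begin{equation}\label{comp}
E_i(\psi_t)\geq-Ct,\qquad\cC_i(\rho_t,\psi_t)\leq rt .
\end{equation}

\emph{Step 2: passing to test configurations.} Since $\Psi\leq0$, it extends as a $\theta_i$-psh function across $z=0$, and $\psi_t$ is nonincreasing in $t$. Thus every slice has finite energy, and $\Psi$ has zero Lelong numbers where $z\neq0$. The multiplier ideal $\mathcal I(k\Psi)$, of germs $g$ with $|g|^2e^{-k\Psi}$ integrable, is therefore a $\mathbb C^*$-invariant ideal cosupported in $M\times\{0\}$.

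By \cite[\S5]{BBJ} there is $k_0$, independent of $k$, such that $\mathcal O((k+k_0)L_i)\otimes\mathcal I(k\Psi)$ is generated by finitely many sections $z^{b_j}s_j$, with $s_j\in H^0(M,(k+k_0)L_i)$. Take a normal test configuration dominating $\cX$ and the blow-up of $\mathcal I(k\Psi)$, and let $D_k$ be the divisor of this ideal on it. Then $\cL_{i,k}=L_i-D_k/(k+k_0)$ is a semiample test configuration. The functions
\[
\psi_{k,t}=\frac1{k+k_0}\log\sum_je^{-b_jt}|s_j|^2
\]
define a smooth psh metric on it, where the norm has curvature $(k+k_0)\theta_i$. The Ohsawa--Takegoshi theorem gives $k\psi_t\leq(k+k_0)\psi_{k,t}+C_k$ for $t\geq1$. As $\psi_t\leq0$, we get $\psi_t\leq\psi_{k,t}+C_k$, and so
\begin{equation}\label{Ek}
E_i(\psi_{k,t})\geq E_i(\psi_t)-C_k .
\end{equation}

\emph{Step 3: the error.} By the definition of the multiplier ideal,
\[
\int_1^\infty e^{-t}\int_Me^{(k+k_0)\psi_{k,t}-k\psi_t}\,d\nu\,dt<\infty .
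\]
So there is a sequence $t\to\infty$ along which (\ref{comp}) holds and the inner integral is at most $e^t$. For these $t$, (\ref{jensen}) gives
\[
(k+k_0)\int_M(\psi_{k,t}-\psi_t)\,d\mu(\rho_t)\leq H(\rho_t)+t+k_0\int_M(-\psi_t)\,d\mu(\rho_t)\leq Ct .
\]
In the last step we used (\ref{tian}), (\ref{lin}) and $\sup_M\psi_t\geq E_i(\psi_t)\geq-Ct$. This constant $C$ does not depend on $k$. Combining with (\ref{comp}) and (\ref{Ek}),
\[
\cC_i(\rho_t,\psi_{k,t})\leq rt+\frac{Ct}{k}+C_k .
\]
Divide by $t$ and use (N2) to get $\cC_i^\na(\cL_0,\cL_{i,k})\leq r+C/k$. Letting $k\to\infty$ proves the first assertion.

The quantities $K^\na$ and $\cC_i^\na$ are unchanged by pulling back to a dominating test configuration. So the $\cL_i$ can be chosen independently and then placed on a common total space. Together with (N1), this proves (\ref{yen}).
\end{proof}

\begin{rem}\label{rJ}
Let $J^\na$ be the slope of Aubin's $J$-functional \cite{BHJ1,BHJ2}. Taking slopes in Proposition \ref{pcoup}(1) and in $K\geq-C(1+I)$ gives
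\[
\cM^\na\geq C^{-1}\sum_{i\geq1}J^\na(\cL_i)-CJ^\na(\cL_0).
\]
If $G$ is trivial, $\|\cL_0\|_G$ is comparable to $J^\na(\cL_0)$ by (P4). A convex combination of this inequality with that of Definition \ref{dK} then shows that the latter is equivalent to $\cM^\na\geq\delta'\sum_{i\geq0}J^\na(\cL_i)$ for some $\delta'>0$.
\end{rem}

\section{Appendix}

Here we prove Proposition \ref{pcoup}. We start from the following estimate \cite[Appendix A]{BBJ}. Let $u,u',v,v'\in\cE^1$, and let $\Lambda$ be the largest of $I(u),I(u'),I(v),I(v')$. Then, with $a=2^{-n}$,
\begin{equation}\label{bbj}
\Big|\int_M(u-u')\big(d\mu(v)-d\mu(v')\big)\Big|\leq C\,I(u,u')^aI(v,v')^a\Lambda^{1-2a}.
\end{equation}
The first step is to allow test functions from another K\"ahler class.

\begin{lem}\label{lmixed}
Let $\psi\in\cH_i$ and $\varphi,\varphi'\in\cE^1$, and let $\Lambda$ be the largest of $I_i(\psi),I(\varphi),I(\varphi')$. Then
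\[
\Big|\int_M\psi\,\big(d\mu(\varphi)-d\mu(\varphi')\big)\Big|\leq C\,I(\varphi,\varphi')^a\Lambda^{1-a}.
\]
\end{lem}

\begin{proof}
Fix $\eps>0$ with $\eps\theta_i\leq\theta\leq\eps^{-1}\theta_i$. Then $\eps\psi\in\cH$ and $\theta_{\eps\psi}\leq\eps^{-1}\theta_i+\eps\theta_{i,\psi}$. Hence
\[
I(\eps\psi)=\frac{\eps^2}V\sum_{k=0}^{n-1}\int_M\sqrt{-1}\partial\psi\wedge\bar\partial\psi\wedge\theta^k\wedge\theta_{\eps\psi}^{n-1-k}\leq CI_i(\psi).
\]
Now apply (\ref{bbj}) with $u=\eps\psi$ and $u'=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pcoup}]
Write $d=d_1(\varphi,\varphi')$ and $D=1+d_1(0,\varphi)+d_1(0,\varphi')$.

\emph{Part (2) for $J_\chi$.} This is known, and we recall the argument. Let $v=(\varphi+\varphi')/3$ and $u=\max(\varphi,\varphi')$. The difference $J_\chi(\varphi)-J_\chi(\varphi')$ is the integral of $\varphi-\varphi'$ against a combination of wedge products of $\chi,\theta_\varphi,\theta_{\varphi'}$. Since $3\theta_v=\theta+\theta_\varphi+\theta_{\varphi'}$,
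\[
|J_\chi(\varphi)-J_\chi(\varphi')|\leq C\int_M\big((u-\varphi)+(u-\varphi')\big)d\mu(v).
\]
By \cite[Theorem 5.5]{Da}, $I(u,\varphi)\leq\int_M(u-\varphi)d\mu(\varphi)\leq Cd$. Also $I(u)\leq CD$ by (P4), and $I(v)\leq CD$ by convexity of Aubin's $J$-functional. So (\ref{bbj}) gives
\[
\int_M(u-\varphi)\,d\mu(v)\leq Cd+Cd^aD^{1-a}\leq Cd^aD^{1-a}.
\]
The same holds with $\varphi'$. This is the H\"older estimate. Taking $\varphi'=0$, and using (P4) and invariance under constants, we get $|J_\chi|\leq C(1+I)$.

\emph{Part (1).} Normalize $\sup_M\psi=0$. Then $-E_i(\psi)\geq I_i(\psi)/(n+1)$ and $\int_M\psi\,d\nu\geq-C$. Lemma \ref{lmixed} with $\varphi'=0$ and Young's inequality give
\[
\int_M\psi\,d\mu(\varphi)\geq-\frac{I_i(\psi)}{2(n+1)}-C(1+I(\varphi)).
\]
Adding the bound for $J_{\theta_i}$ proves (1).

\emph{Part (2) for $\cR_i$.} We have $\cR_i(\varphi)\leq\cC_i(\varphi,0)=J_{\theta_i}(\varphi)$. With (1), this gives $|\cR_i|\leq C(1+I)$. It also shows that both $\cR_i(\varphi)$ and $\cR_i(\varphi')$ can be computed using only those $\psi$ with $I_i(\psi)\leq CD$. For such $\psi$, Lemma \ref{lmixed} and the estimate for $J_{\theta_i}$ give $|\cC_i(\varphi,\psi)-\cC_i(\varphi',\psi)|\leq Cd^aD^{1-a}$. Now take the infimum.

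\emph{Part (3).} Regard the paths $\varphi_t,\psi_t$ as rotation invariant functions $\Phi,\Psi$ on the product of $M$ with an annulus. Let $\pi$ be the projection to the annulus, and put $\Theta=\theta+\ddb\Phi$ and $\Theta_i=\theta_i+\ddb\Psi$. For smooth paths, the curvature formula for Deligne pairings reads
\[
\ddb\,\cC_i(\varphi_t,\psi_t)=\pi_*\Big(\frac{\Theta_i\wedge\Theta^n}{V}-\frac{\underline{\theta_i}\,\Theta^{n+1}}{(n+1)V}-\frac{\Theta_i^{n+1}}{(n+1)V_i}\Big).
\]
This is an identity obtained by integration by parts, so it holds in any classes. It extends to bounded psh paths by decreasing approximation and Bedford--Taylor continuity. For geodesics the last two terms vanish and the first is nonnegative. Bounded geodesics are Lipschitz in $t$ for the sup norm, so $\cC_i(\varphi_t,\psi_t)$ is continuous up to the endpoints. Hence it is convex.

Finally let $\varphi,\varphi'\in\cH$, let $\psi,\psi'\in\cH_i$ attain $\cR_i(\varphi),\cR_i(\varphi')$, and join each pair by a geodesic on $[0,1]$. Each $\psi_t$ is a decreasing limit of elements of $\cH_i$. Therefore
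\[
\cR_i(\varphi_t)\leq\cC_i(\varphi_t,\psi_t)\leq(1-t)\cR_i(\varphi)+t\cR_i(\varphi').
\]
By (2) and (P3), this extends to endpoints in $\cE^1$.
\end{proof}

\end{document}
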